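# Unirationality of the moduli spaces of K3 surfaces of genus 15, 19, 26 and 32

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space $\mathcal F_g$ of polarized K3 surfaces is unirational for $g=15,19,26,32$. In genus 19 we prove the conjecture of Kanemitsu and Mukai describing the general surface. We also show that $\mathcal F_{32}$ is birational to $\mathcal F_5$.

## 1. Introduction

Let $\mathcal F_g$ be the 19-dimensional moduli space of complex K3 surfaces with a primitive polarization of degree $2g-2$. It was known to be unirational in the following cases:

- $g\le5$ (classical), and $6\le g\le 13$, $g=16,18,20$ (Mukai [Mu2]);
- $g=14$ (Nuer [Nu], Farkas–Verra [FV]) and $g=22$ (Farkas–Verra [FV]);
- $g=21$ (Meng [Me]).

Mukai has announced the case $g=17$ (see [HS, §7]), and Karzhemanov [Ka] states the result for $g=33$. In the other direction, $\mathcal F_g$ has nonnegative Kodaira dimension for $g=41,43,44,47$ and $g\ge49$ [GHS].

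**Theorem A.** *The space $\mathcal F_g$ is unirational for $g=15,19,26$ and $32$.*

With the known cases and Mukai's announced one, this gives unirationality for every $g\le22$. Theorem A follows from four descriptions of the general surface.

Let $C$ be a curve of genus two. Let $N$ be the moduli space of stable rank three bundles on $C$ with fixed determinant of degree one, and let $\Theta$ be its ample generator. The normalized Poincaré bundle $\mathcal U$ restricts to bundles $U_x$ on $N$, for $x\in C$. For general sections $s_p$ of $U_p$ and $s_q$ of $U_q$, put
$$S=\{s_p=s_q=0\}\subset N,\qquad h=\Theta|_S .$$
Benedetti, Bolognesi, Faenzi and Manivel [BBFM] proved that $S$ is a K3 surface of degree 36. They left open whether the family is locally complete. The following was conjectured in [KM, §1.2].

**Theorem B.** *For general $(C,p,q,s_p,s_q)$:*

1. *$(S,h)$ is a general primitively polarized K3 surface of genus 19.*
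2. *Every $U_x|_S$ is stable, with Mukai vector $(3,h,6)$.*
3. *The map $x\mapsto U_x|_S$ sends $C$ birationally onto a one-nodal plane section of the quartic surface $T=M_S(3,h,6)$.*
4. *The data $(C,\{(p,[s_p]),(q,[s_q])\})$ correspond birationally to pairs ($S$, tangent plane of $T$). Here the data are taken up to isomorphism and up to the action of $J(C)[3]$ on $N$.*

**Theorem C.** *A general K3 surface of genus 15 is the variety of 3-dimensional subspaces of $\mathbb C^8$ that are isotropic for six two-forms satisfying*
$$\alpha_1\wedge\beta_1+\alpha_2\wedge\beta_2+\alpha_3\wedge\beta_3=0 .$$
*One may take general $\alpha_i$ and a general solution $(\beta_i)$ of this linear equation.*

Let $\dim V=6$, and let $W\subset S^2V$ be a net of quadrics. Tensoring with the determinant form of $\mathbb C^2$ turns each $w\in W$ into a skew form $\omega_w$ on $V^\vee\otimes\mathbb C^2$. Let $\widetilde Z(W)\subset \mathrm{Gr}(5,V^\vee\otimes\mathbb C^2)$ be the scheme of subspaces isotropic for all $\omega_w$. Put $Z(W)=\widetilde Z(W)/\!/\mathrm{PGL}_2$.

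**Theorem D.** *For general $W$, the scheme $Z(W)$ is a K3 surface of genus 32. This defines a birational map $\mathcal F_5\dashrightarrow\mathcal F_{32}$. The universal K3 surface of genus 32 is unirational.*

Since $\mathcal F_{32}$ is birational to Hassett's divisor $\mathcal C_{62}$ of special cubic fourfolds [Ha], that divisor is also unirational.

**Theorem E.** *A K3 surface of genus 26 and Picard rank one is determined by a rank five hermitian bundle on a curve of genus two. These bundles are dense in a unirational component of the moduli stack of hermitian bundles.*

Sections 2 and 3 are independent of each other and of §§4–6, and each has its own notation.

## 2. Genus 19

### 2.1. Setup

Take the fixed determinant to be $\mathcal O(w)$, with $w$ a Weierstrass point. Let $\mathfrak M$ be the stack of all rank three bundles with this determinant, and let $\mathcal E$ be the universal bundle. Put
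$$\mathcal D=(\det R\Gamma(C,\mathcal E)\otimes\det\mathcal E_w)^{-1},\qquad \mathcal U=\mathcal E\otimes\mathcal D .$$
Scalars act trivially on $\mathcal U$, so it descends to $N\times C$. We use the following known facts.

- **(N1)** $N$ is a smooth projective eightfold with $\operatorname{Pic}N=\mathbb Z\Theta$, $K_N=\Theta^{-2}$ and $\det U_x=\Theta$ [Ra].
- **(N2)** $U_x$ is globally generated, $h^0(U_x)=9$, and $\mathbb P(U_x)\to\mathbb P^8$ is surjective. This map is the Hecke map followed by the theta map [BBFM, §2], [KM, §1.2].
- **(N3)** $\mathcal U$ defines a fully faithful functor $D^b(C)\to D^b(N)$ [LM, Theorem A]. Thus $\dim\operatorname{Hom}(U_x,U_y)=\delta_{xy}$ and $\operatorname{Ext}^2(U_x,U_y)=0$.
- **(N4)** The smooth two-dimensional zero loci $S$ are K3 surfaces with $h^2=36$. This is proved in [BBFM, §4] for a special choice $p=q$, and follows in general by deformation.

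Grothendieck–Riemann–Roch gives $\mathrm{ch}_2(T_N)=\mathrm{ch}_2(\mathcal End\,U_x)$. Put $m=\mathrm{ch}_2(U_x|_S)$. The normal sequence of $S$ gives $-24=(6m-36)-2m$. Hence $m=3$ and $v(U_x|_S)=(3,h,6)$.

### 2.2. A vanishing theorem

**Proposition 2.1.** *Let $(p,q)$ be general. Then every $U_x|_S$ is simple. Moreover $\operatorname{Hom}(U_x|_S,U_y|_S)=0$ for $\{x,y\}=\{p,q\}$, and for all but finitely many pairs $x\ne y$.*

We use Teleman's method [Te1, Te2], including the borderline case used for quiver moduli in [Me].

*Proof.* Put $\mathcal F_i=\bigwedge^i(U_p\oplus U_q)^\vee\otimes U_x^\vee\otimes U_y$. By the Koszul complex and (N3), it suffices to show that $H^i(N,\mathcal F_i)=0$ for $1\le i\le6$. Serre duality replaces $H^i(\mathcal F_i)$ by $H^{8-i}(\mathcal F_{6-i})$, with $x$ and $y$ exchanged. So the case $i=6$ follows from (N3), and it remains to prove
$$H^k(N,\mathcal F_i)=0\qquad(1\le i\le 3,\ k\le4).\tag{1}$$

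*Step 1: $H^*(\mathfrak M,\mathcal F_i)=0$ for $i\ge1$.* Uniformize at a point different from $p,q,x,y,w$. This presents $\mathfrak M$ as the quotient of the affine Grassmannian $\mathrm{Gr}$ by an ind-affine group $\Gamma$ [BL]. On $\mathrm{Gr}$, the bundle $\mathcal F_i$ is a sum of copies of the anti-ample line bundle $\mathcal D^{-i}$.

Schubert varieties have rational singularities, so on them $\mathcal D^{-i}$ has cohomology only in the top degree. Their dimensions tend to infinity. Passing to the limit gives $H^*(\Gamma^n\times\mathrm{Gr},\mathcal F_i)=0$ for all $n$. The descent spectral sequence proves the claim.

*Step 2: two unstable strata.* By Step 1, it suffices to show that the local cohomology of $\mathcal F_i$ along the unstable locus vanishes in degrees $\le5$. Only Harder–Narasimhan strata of codimension $c\le5$ can contribute. There are two of these, both consisting of extensions $0\to E_1\to E\to E_2\to0$:

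| stratum | (rank, degree) of $E_1$ | (rank, degree) of $E_2$ | $c$ |
|---|---|---|---|
| $\mathfrak S_1$ | $(2,1)$ | $(1,0)$ | 3 |
| $\mathfrak S_2$ | $(1,1)$ | $(2,0)$ | 4 |

For either stratum $\mathfrak S$, let $\mathfrak Z$ be the stack of pairs $(E_1,E_2)$. Give $E_1$ weight 0 and $E_2$ weight 1. Then $\mathcal D$ has weight 0, and the normal bundle $\nu=\operatorname{Ext}^1(E_1,E_2)$ has weight 1.

The local cohomology sheaf of a bundle $\mathcal F$ along $\mathfrak S$ is filtered by the $\mathcal F\otimes\det\nu\otimes S^n\nu$. The derived pushforward of $\mathcal O_{\mathfrak S}$ to $\mathfrak Z$ consists of $\mathcal O_{\mathfrak Z}$ and terms of positive weight. Only weight zero contributes to cohomology. So if all weights of $\mathcal F$ are at least $-c$, then
$$H^k_{\mathfrak S}(\mathcal F)=H^{k-c}(\mathfrak Z,\ \mathcal F^{(-c)}\otimes\det\nu),\tag{2}$$
where $\mathcal F^{(-c)}$ is the part of weight $-c$.

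Apply this to a summand $\bigwedge^aU_p^\vee\otimes\bigwedge^bU_q^\vee\otimes U_x^\vee\otimes U_y$ with $a+b\le3$. Its weights are at least $-c$. Equality occurs only for $(a,b)=(1,1)$ on $\mathfrak S_1$, and for $\{a,b\}=\{1,2\}$ on either stratum.

*Step 3: the case $(1,1)$.* Fixing $E_2$ cuts out of $\mathfrak Z$ the moduli threefold of rank two bundles with fixed odd determinant. Let $\mathcal G$ be its Poincaré bundle, normalized by $\det\mathcal G_y=\mathcal O(1)$. Then $\det R\Gamma(\mathcal G)=\mathcal O(-1)$, so $\mathcal D$ is trivial and $\det\nu=\mathcal O(-1)$. The bundle in (2) therefore restricts to $\mathcal G_y(-1)=\mathcal G_y^\vee$.

This bundle is acyclic, by Steps 1 and 2 applied in rank two. Indeed, the unstable strata there have codimension $2n+2$ for $n\ge0$, and $\mathcal G_y^\vee$ has weights $-n$ and $-n-1$ on them.

*Step 4: the cases $(2,1)$ and $(1,2)$.* Write $E_1\oplus E_2=E'\oplus L$ with $L$ of rank one. Let $\mathfrak Z'\subset\mathfrak Z$ be the locus where $L$ is fixed, and put $J=\operatorname{Pic}^0C$. The map
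$$J\times\mathfrak Z'\to\mathfrak Z,\qquad (M,E',L)\mapsto(E'\otimes M,\ L\otimes M^{-2})$$
is finite, étale and surjective. So it suffices to prove acyclicity on each $J\times\{z\}$.

For a bundle $A$ on $C$, the line bundle $\det R\Gamma(A\otimes M^k)^{-1}$ on $J$ has class $\operatorname{rk}(A)k^2\theta$. It depends on $A$ only through its rank and determinant. Hence $\mathcal D\equiv6\theta$ and $\det\nu\equiv18\theta$. Thus $\mathcal D^{-3}\otimes\det\nu$ is an element of $\operatorname{Pic}^0J$ independent of $z$.

The bundle in (2) is a sum of copies of this element, translated by the point of $\operatorname{Pic}^0J$ attached to a divisor $D$ on $C$. For $(a,b)=(2,1)$,
$$D=p+2q+2x+y\ \text{ on }\mathfrak S_1,\qquad D=-(2p+q+x+2y)\ \text{ on }\mathfrak S_2 .$$
For $(a,b)=(1,2)$, exchange $p$ and $q$.

Nontrivial elements of $\operatorname{Pic}^0J$ are acyclic. So (2) vanishes unless $D$ lies in one linear equivalence class, which depends only on $(C,w)$ and the stratum. For general $(p,q)$ this never happens when $x=y$ or $\{x,y\}=\{p,q\}$. It happens for only finitely many $(x,y)$, because the map $(x,y)\mapsto\mathcal O(2x+y)$ is finite. This proves (1). ∎

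### 2.3. Proof of Theorem B

*Primitivity.* Since $h^2=36$, we only have to exclude $h=3h'$. Fix $(C,p,q)$. The universal zero locus over $\mathbb P^8\times\mathbb P^8$ is a $\mathbb P^5\times\mathbb P^5$-bundle over $N$. Hence $h$ generates the Picard group of its generic fibre $S_\eta$.

A geometric class $h'$ with $3h'=h$ would be Galois invariant. The Brauer obstruction to its descent is killed by 3, and also by $h^0(h')=4$. So $h'$ would descend to $S_\eta$, a contradiction.

*The parameter space.* Consider curves $y^2=t^5+t^3+a_2t^2+a_1t+a_0$, with $w=\infty$ and two marked points $p,q$. These form a rational fivefold, because $a_2,p,q$ determine $a_1,a_0$. The bundle $\mathcal U$ is defined over its function field. Adding $[s_p]$ and $[s_q]$ gives a rational variety $\mathcal B$ of dimension 21, with a map $\mathcal B\dashrightarrow\mathcal F_{19}$.

By [Mu1], the moduli space $\mathrm{Spl}$ of simple sheaves on $S$ with vector $(3,h,6)$ is a smooth surface, possibly non-separated, with a symplectic form $\eta$. Proposition 2.1 gives a map $j:C\to\mathrm{Spl}$ which is generically injective and has finite fibres.

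*Reconstruction.* We claim that $(S,C,j)$ determines the remaining data up to $J[3]$.

First, $j$ determines $\mathcal U|_{S\times C}$ up to a line bundle from $C$. Since the determinant is fixed, this determines the embedding $S\subset N$ up to $J[3]$. By Krull–Schmidt, the normal bundle $U_p|_S\oplus U_q|_S$ then determines $\{j(p),j(q)\}$. So there are finitely many possibilities for $\{p,q\}$.

Next, a section of $U_p$ vanishing on $S$ has a derivative in $\operatorname{Hom}_S(U_p\oplus U_q,U_p)=\mathbb C$. If there were two independent such sections, some nonzero section would vanish to order two along $S$. Then $\mathbb P(U_p)\to\mathbb P^8$ would be nowhere submersive over $S$. This contradicts (N2), because $S$ passes through a general point of $N$. Thus $[s_p]$ is determined, and likewise $[s_q]$.

*Dominance.* Suppose a general fibre of $\mathcal B\dashrightarrow\mathcal F_{19}$ has dimension at least 3. Choose in it a three-dimensional polydisc $\Delta$ over which the family of surfaces is trivial. We obtain a family of curves $\mathcal C\to\Delta$ and a map $j:\mathcal C\to\mathrm{Spl}$.

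Contraction with $j^*\eta$ gives linear maps $T_b\Delta\to H^0(K_{C_b})=\mathbb C^2$. Let $\Delta'$ be an integral curve of a nonzero vector field lying in their kernels. Then $j^*\eta$ vanishes on $\mathcal C|_{\Delta'}$, so $j$ has rank one there. Hence the curves $j_b(C_b)$, for $b\in\Delta'$, coincide near a general point.

The maps $j_b$ are algebraic and generically injective, so $(C_b,j_b)$ is constant along $\Delta'$. This contradicts reconstruction. We have proved (1) and the unirationality of $\mathcal F_{19}$.

*Stability.* We may now assume that $\operatorname{Pic}S=\mathbb Zh$. A destabilizing torsion-free quotient of $U_x|_S$ would be globally generated with $c_1\le0$. It would therefore be trivial and would split off, contradicting simplicity. Stability is open and $C$ is proper, so (2) follows.

*The curve.* The Picard group of $T$ is $v^\perp/\mathbb Zv$ for $v=(3,h,6)$. It is generated by $(1,0,-2)$, which has square 4. So $T$ is a quartic.

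The complex $R\pi_{S*}\mathcal U$ is the image of a rank one sheaf on $j(C)$ under the twisted Fourier–Mukai equivalence [Ca]. It has rank $-2$ and $c_1=-h$, and its vector is orthogonal to $v$. So this vector is $(-2,-h,-8)$, which has square 4. Hence $j(C)^2=4$, and $j(C)$ is a plane section of geometric genus two.

By reconstruction, these sections vary in a two-dimensional family for fixed $S$. So $j(C)$ is a general tangent section, and it has a single node. This proves (3).

*Birationality.* For (4), it remains to see that $\{j(p),j(q)\}$ determines $\{p,q\}$. It suffices to show that the two points $x,y$ over the node are different from $p$ and $q$. By Step 4 above, after possibly exchanging $x$ and $y$, the divisor $p+2q+2x+y$ lies in one of two fixed classes. If $x$ or $y$ equalled $p$ or $q$, one of $3p+2q$, $p+4q$, $2p+2q$, $p+3q$ would lie on one of finitely many fixed curves in $\operatorname{Pic}C$. This is false for general $(p,q)$. ∎

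## 3. Genus 15

Let $\dim V=8$, and write exterior products by juxtaposition. Put
$$\mathcal Q=\Big\{(\alpha,\beta)\in(\textstyle\bigwedge^2V)^3\times(\bigwedge^2V)^3:\ \sum\alpha_i\beta_i=0\Big\}.$$
For $q\in\mathcal Q$, let $Z_q$ be the scheme of three-dimensional quotients $V\to U$ that kill all six bivectors. Let $L$ be the Plücker line bundle.

We exhibit a smooth point of a rational component of $\mathcal Q$ at which the family $(Z_q,L)$ is versal. The fibre there is a K3 carpet in the sense of [BE, GP].

### 3.1. A special point

Let $G=\mathrm{SL}_2\times\mathrm{SL}_2$ and $V=S^3\mathbb C^2\boxtimes\mathbb C^2$. Use the basis $x_i=u^{3-i}v^i\otimes u$, $y_i=u^{3-i}v^i\otimes v$, for $0\le i\le3$. The two columns below span copies of the adjoint representations of the two factors:
$$\begin{aligned}
\phi_+&=x_0x_3-3x_1x_2,&\psi_+&=x_0y_2+x_2y_0-2x_1y_1,\\
\phi_0&=x_0y_3+y_0x_3-3x_1y_2-3y_1x_2,&\psi_0&=x_0y_3+x_3y_0-x_1y_2-x_2y_1,\\
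\phi_-&=y_0y_3-3y_1y_2,&\psi_-&=x_1y_3+x_3y_1-2x_2y_2 .
\end{aligned}$$
Expanding gives
$$\phi_0^2-4\phi_+\phi_-+3(\psi_0^2-4\psi_+\psi_-)=0 .$$
This is the Bianchi identity of the symmetric space $G_2/\mathrm{SO}_4$.

Fix $c$ with $c^2=-3$, and put $\alpha_i=\phi_i+c\psi_i$ and $\bar\alpha_i=\phi_i-c\psi_i$. The identity becomes
$$\alpha_0\bar\alpha_0-2\alpha_+\bar\alpha_--2\alpha_-\bar\alpha_+=0 ,$$
so it defines a point $q_0\in\mathcal Q$. Let $G$ act on $\mathcal Q$ through $V$ and through orthogonal changes of the six bivectors. Then $q_0$ is fixed. The span of the $\alpha_i$ is invariant under the diagonal $\mathrm{SL}_2$.

We will need the following contractions, where $\partial_z(z'z)=z'$.

| $z$ | $\partial_z\alpha_0$ | $\partial_z\alpha_+$ | $\partial_z\alpha_-$ |
|---|---|---|---|
| $y_3$ | $(1+c)x_0$ | $0$ | $y_0+cx_1$ |
| $x_3$ | $(1-c)y_0$ | $x_0$ | $-cy_1$ |
| $y_2$ | $-(3+c)x_1$ | $cx_0$ | $-3y_1-2cx_2$ |
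| $y_1$ | $(3-c)x_2$ | $-2cx_1$ | $3y_2+cx_3$ |
| $x_2$ | $-(3-c)y_1$ | $-3x_1-cy_0$ | $2cy_2$ |
| $x_1$ | $(3+c)y_2$ | $3x_2+2cy_1$ | $-cy_3$ |

**Lemma 3.1.** *At $q_0$ we have $\sum\alpha_i\cdot\bigwedge^2V=\bigwedge^4V$.*

*Proof.* The bivector $\alpha_0$ is nondegenerate. The operators $a_\pm=\alpha_\pm\alpha_0^{-1}$ are self-adjoint for the symplectic form $\alpha_0^{-1}$. We first show that they generate $\operatorname{End}V$.

Grade $V$ by $\deg x_i=i$ and $\deg y_i=i+1$, so that $a_\pm$ has degree $\mp1$. The table gives, up to nonzero scalars,
$$a_-x_0=y_0+cx_1,\qquad a_-^2x_0=(1-c)x_2-2y_1,\qquad a_+a_-^2x_0=cy_0+(6+c)x_1 .$$
The first and third vectors span $V_1$, and the maps $a_-:V_1\to V_2\to V_3\to V_4$ are onto. So $x_0$ generates $V$. By the diagonal Weyl symmetry, so does $y_3$.

If there were a proper nonzero invariant subspace, there would be a graded one $M$, obtained as a torus limit. Then $y_3\notin M$, so $x_0\in M^\perp$. Since $M^\perp$ is invariant, $M^\perp=V$, which is absurd. By Burnside's theorem, $a_\pm$ generate $\operatorname{End}V$.

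By duality, it now suffices to show that an element $\omega\in\bigwedge^4V$ killed by all $\alpha_i$ is zero. We use commutators of Lefschetz operators, as in [LL]. Put $\mathcal J=\{\gamma\in\bigwedge^2V:\gamma\omega=0\}$.

Since $\omega$ has middle degree and $\alpha_0\omega=0$, it is also killed by the contraction $\Lambda$ with $\alpha_0^{-1}$. Up to a nonzero constant, $[[\Lambda,\gamma],\gamma']$ is multiplication by $\gamma\alpha_0^{-1}\gamma'+\gamma'\alpha_0^{-1}\gamma$. Hence $\mathcal J\alpha_0^{-1}$ is a unital Jordan algebra containing $a_\pm$.

By Cohn's theorem [Co], every reversal-invariant noncommutative polynomial in two variables is a Jordan polynomial. So $\mathcal J\alpha_0^{-1}$ contains every self-adjoint operator. Thus $\mathcal J=\bigwedge^2V$, and $\omega=0$. ∎

Consequently $q_0$ has a neighbourhood $\mathcal Q^\circ$ which is a vector bundle of rank $84-70=14$ over an open subset of $(\bigwedge^2V)^3$. In particular, $\mathcal Q^\circ$ is smooth and rational.

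### 3.2. The special fibre

**Lemma 3.2.** *The scheme $Z_0=Z_{q_0}$ is a ribbon on $\Pi=\mathbb P^1\times\mathbb P^1$ with ideal $I\cong K_\Pi$. Moreover $L|_\Pi=\mathcal O(7,1)$.*

*Proof.* Take the Borel subgroup of $G$ fixing the line of $x_0$. It stabilizes exactly two five-dimensional subspaces of $V$. The quotient by $\langle x_0,x_1,x_2,x_3,y_0\rangle$ does not kill $\phi_-$. The quotient $U_0=\langle x_3,y_2,y_3\rangle$ by $\langle x_0,x_1,x_2,y_0,y_1\rangle$ lies in $Z_0$. So every component of $Z_0$ contains $U_0$. The orbit of $U_0$ is $\Pi$, and the weight of $\det U_0$ gives $L|_\Pi=\mathcal O(7,1)$.

In the standard chart at $U_0$, regard $x_0,x_1,x_2,y_0,y_1$ as variable vectors of $U_0$. The opposite unipotent subgroup translates the coefficients of $x_3$ and $y_2$ in $x_2$. So in this chart $Z_0=\mathbb A^2\times Z'$, where $Z'$ is the slice on which $x_2=ty_3$ for some $t$. The linearized equations are
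$$\begin{gathered}x_0x_3=x_0y_2=0,\qquad x_0y_3+y_0x_3-3x_1y_2=x_0y_3-y_0x_3-x_1y_2=0,\\ y_0y_3-3y_1y_2=x_1y_3+x_3y_1-2x_2y_2=0 .\end{gathered}$$
On the slice they give $x_0=y_0=y_1=0$ and $x_1=-2ty_2$.

The one-parameter group that gives $x_i$ weight $i$ and $y_i$ weight $i-1$ acts trivially on this tangent line. It therefore acts trivially on the germ of $Z'$. So this germ lies in the fixed locus
$$x_0=y_0=y_1=0,\qquad x_1=sy_2,\qquad x_2=ty_3 .$$
There the full equations are $st=s+2t=0$. Hence the germ is $\operatorname{Spec}\mathbb C[t]/(t^2)$, and $Z_0$ is a ribbon on $\Pi$. The weight of $t$ is the sum of the weights of the two coordinates on $\mathbb A^2$. So the homogeneous line bundle $I$ is $K_\Pi$. ∎

In particular $h^0(\mathcal O_{Z_0})=1$, $h^1(\mathcal O_{Z_0})=0$ and $L^2=28$.

**Lemma 3.3.** *The family $Z_q$ is flat near $q_0$, and its fibres there have trivial dualizing sheaf.*

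*Proof.* Put $R=\ker(V\to U)$. The vanishing of the $\alpha_i$ in $\bigwedge^2U$ imposes nine equations. On their zero scheme, the relation $\sum\alpha_i\beta_i=0$ says that $\beta$ is a section of the kernel $\mathcal K$ of
$$(\textstyle\bigwedge^2U)^{\oplus3}\xrightarrow{\ \alpha\ }R\otimes\det U .$$
The first three rows of the table show that this map is onto at $U_0$. Every orbit closure of the diagonal $\mathrm{SL}_2$ in $\Pi$ contains $U_0$, so the map is onto along $\Pi$. Thus $\mathcal K$ is a bundle of rank 4 near $Z_0$, with determinant $L^2$.

So the family is locally cut out by 13 equations in a Grassmannian of dimension 15, and $\dim Z_0=2$. This gives flatness. Adjunction gives $\omega_{Z_q}=L^{-8+6+2}=\mathcal O$. ∎

### 3.3. Proof of Theorem C

A first-order deformation of $(Z_0,L)$ induces a section of $\mathcal T^1_{Z_0}=I^{-2}=\mathcal O_\Pi(4,4)$. We claim that this section determines the deformation. Since $H^1(\mathcal O_{Z_0})=0$, we must show that $L$ is obstructed along every nonzero class in $H^1(T_{Z_0})$.

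The sheaf $T_{Z_0}$ is filtered by $T_\Pi\otimes I$, $\mathcal Hom(I,I)=\mathcal O_\Pi$ and $T_\Pi$. So $H^1(T_{Z_0})$ is a quotient of the cokernel of
$$H^0(\mathcal O_\Pi)\to H^1(T_\Pi\otimes K_\Pi)=\mathbb C^2 .$$
Suppose this map were zero. Then some derivation $\mathcal O_{Z_0}\to I$ would restrict to the identity on $I$, and its kernel would define a retraction $Z_0\to\Pi$. Since $H^1(I)=0$ and $H^0(\mathcal O(5,-1))=0$, the bundle $L$ and all its sections would be pulled back from $\Pi$. This contradicts very ampleness. Hence $h^1(T_{Z_0})\le1$.

On $H^1(T_\Pi\otimes K_\Pi)$, the obstruction to extending $L$ is the Serre pairing with $c_1(L|_\Pi)$. It takes values in $H^2(K_\Pi)=H^2(\mathcal O_{Z_0})$ and is nonzero. This proves the claim.

The resulting map $T_{q_0}\mathcal Q\to H^0(\mathcal O(4,4))$ is $G$-equivariant, and its target is irreducible. To see that it is nonzero, replace $\phi_+$ by $\phi_++\varepsilon y_2y_3$. The relation is preserved, because $y_2y_3\phi_-=0$. The first linearized equation becomes $x_0x_3+y_2y_3=0$, which has no solution. So the point $U_0$ does not lift, and the deformation is not locally trivial.

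The Kodaira–Spencer map is therefore surjective. Hence the classifying map from $\mathcal Q^\circ$ to the stack of polarized schemes is smooth near $q_0$.

Choose an arc through $q_0$ whose class $f\in H^0(\mathcal O(4,4))$ has a smooth zero curve. Locally the family over this arc has equation $t^2=\varepsilon(f+O(\varepsilon))$, so its nearby fibres are smooth. By Lemmas 3.2 and 3.3 they are K3 surfaces of degree 28. The polarization is primitive because 14 is squarefree. Smooth maps are open, so the rational variety $\mathcal Q^\circ$ dominates $\mathcal F_{15}$. ∎

## 4. Stable sheaves

From now on $\operatorname{Pic}S=\mathbb ZH$ and $H^2=2d$. Constructions made for all such surfaces apply to the geometric generic point of $\mathcal F_{d+1}$. They therefore spread out over a generically finite cover, and we count dimensions in this sense.

We write Mukai vectors as $(r,c,s)$, where $c_1=cH$. Thus
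$$\chi(v,v')=rs'+r's-2dcc' .$$
"Stable" means slope stable. A stable sheaf $Y$ satisfies $\chi(Y,Y)\le2$. If $r>0$, $\gcd(r,c)=1$ and $\chi(v,v)=2$, there is a unique stable sheaf with vector $v$, and it is locally free [Hu, Ch. 10].

The *factors* of a torsion-free sheaf are the stable torsion-free factors of a refinement of its Harder–Narasimhan filtration. The next two lemmas use standard arguments of Mukai and Yoshioka [Yo].

**Lemma 4.1.** *Let $E$ be a stable bundle, and let $G$ be torsion-free with $\mu_{\min}(G)>\mu(E)$. For a subspace $M\subset\operatorname{Ext}^1(G,E)$, let*
$$0\to E\otimes M^\vee\to X\to G\to0$$
*be the associated extension. Then all factors of $X$ have slope in $(\mu(E),\mu_{\max}(G)]$. This also holds for twisted sheaves. If $r_Ec_G-r_Gc_E=1$, then $X$ is stable.*

*Proof.* The upper bound is clear. A stable quotient of $X$ of slope at most $\mu(E)$ receives no nonzero map from $G$, so it receives one from $E$. It is then isomorphic to $E$. But $\operatorname{Hom}(X,E)=0$ by construction.

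In the last case, the additive integer $r_Ec-rc_E$ is positive on every factor and equals 1 on $X$. So there is only one factor. ∎

For $d$ odd, let $B$ be the stable bundle with vector $(2,1,\frac{d+1}2)$.

**Lemma 4.2.** *Let $G$ be stable with vector $(5,3,s)$, where $(d,s)=(31,56)$ or $(25,45)$. Then $R\operatorname{Hom}(B,G)$ is concentrated in degree 0, of dimension 6 or 5 respectively. The evaluation map $B\otimes\operatorname{Hom}(B,G)\to G$ is onto, and its kernel is stable.*

*Proof.* The stated dimensions are the values of $\chi(B,G)$, and $\operatorname{Ext}^2(B,G)=0$ by stability. A nonsplit extension $X$ of $G$ by $B$ would be stable with $\chi(X,X)\ge12$. So $\operatorname{Ext}^1(B,G)=0$.

Put $\delta=2c-r$. The kernel of the evaluation map contains no copy of $B$, so each of its factors has $\delta\le-1$. The kernel is nonzero for rank reasons. Hence the image has $\delta\ge1$. Since $G$ is stable with $\delta=1$, the image has finite colength $l$ in $G$.

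The kernel thus has $\delta=-1$ and is stable. Its vector is $(7,3,40+l)$ or $(5,2,20+l)$ respectively. The inequality $\chi\le2$ forces $l=0$. ∎

## 5. Genus 32

### 5.1. The net of quadrics

Let $d=31$. Let $A$ be the stable bundle with vector $(5,2,25)$, and put $V=\operatorname{Hom}(A,B)$. Apply Lemma 4.2 to $A^\vee(H)$. We get $\dim V=6$, $\operatorname{Ext}^{>0}(A,B)=0$, and an exact sequence
$$0\to K\to V\otimes B\to A^\vee(H)\to0,\tag{3}$$
where $K$ is stable with vector $(7,3,40)$. Dually, $A$ is a subbundle of $V^\vee\otimes B$, and $K$ is its annihilator.

We have $\chi(A,K)=3$. A nonsplit extension of $K$ by $A$ would be stable with $\chi=10$, so $\operatorname{Ext}^{>0}(A,K)=0$. By (3), the space
$$W=\operatorname{Hom}(A,K)=\ker\big(V\otimes V\to H^0(A^\vee\otimes A^\vee(H))\big)$$
has dimension 3, and $A^\vee\otimes A^\vee(H)$ has no higher cohomology.

The summand $S^2V$ has dimension 21. It maps to $H^0(\bigwedge^2A^\vee\otimes H)$, which has dimension 18 by Riemann–Roch. Hence $W\subset S^2V$. Each fibre $A_s\subset V^\vee\otimes B_s$ is isotropic for all $\omega_w$.

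Let $P\to S$ be the $\mathrm{PGL}_2$-bundle of projective frames of $B$. We have constructed an equivariant map $P\to\widetilde Z(W)$.

By the Hilbert–Mumford criterion, a subspace $U\in\mathrm{Gr}(5,V^\vee\otimes\mathbb C^2)$ is stable, or equivalently semistable, exactly when $\dim U\cap(V^\vee\otimes\ell)\le2$ for all lines $\ell$. The image of $P$ consists of stable points, as follows.

Put $k=\dim A_s\cap(V^\vee\otimes\ell)$ and $B'=\ker(B\to B_s/\ell)$. Then $\dim\operatorname{Ext}^1(B',A)=k$. The universal extension is stable and has $\chi=2k^2+2k-2$. So $k\le1$.

### 5.2. A presentation of a point

**Proposition 5.1.** *For $s\in S$, trivialize $\det B_s$ and put $L_s=\ker(W\otimes A_s\to V\otimes B_s)$. There is an exact sequence*
$$A\otimes L_s\to K\otimes A_s\to B\otimes B_s^\vee\to\mathcal O_s\to0 .$$

*Proof.* Put $G_1=\ker(B\otimes B_s^\vee\to\mathcal O_s)$. It is semistable of slope $1/2$, and $\operatorname{Hom}(B,G_1)=0$. From (3) and its dual we get $\operatorname{Hom}(K,G_1)=A_s$ and $\operatorname{Ext}^1(A,G_1)=0$.

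We use the following observation twice. Suppose that $E\otimes\operatorname{Hom}(E,G)\to G$ is not onto. Its image then lies in a subsheaf $G'$ of colength one, and $\dim\operatorname{Ext}^1(G',E)\ge\operatorname{rk}E$. Lemma 4.1 gives a sheaf $X$ of class $[G]-[\mathrm{pt}]+\operatorname{rk}(E)[E]$.

*The map $K\otimes A_s\to G_1$ is onto.* Otherwise we obtain $X$ of class $7[K]+2[B]-2[\mathrm{pt}]$, with slopes in $(3/7,1/2]$. Its factors have classes $x[K]+y[B]-n[\mathrm{pt}]$ with $x\ge0$, $y\ge1$ and
$$x^2+6xy+y^2-1\le n(7x+2y).$$
So $n\ge1$ unless the factor is $B$. Such a factor would be the maximal destabilizing subsheaf, which is impossible since $\operatorname{Hom}(B,X)=0$.

A single factor $(x,y,n)=(7,2,2)$ violates the inequality, since $136>106$. Two factors would each have $y=n=1$, hence $x\le2$. Their values of $x$ could not add up to 7.

Let $G_2$ be the kernel of $K\otimes A_s\to G_1$. It has class $2[A]+3[K]-[\mathrm{pt}]$, and $\operatorname{Hom}(A,G_2)=L_s$. A stable sheaf of class $x[A]+y[K]-n[\mathrm{pt}]$ satisfies
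$$x^2+3xy+y^2-1\le n(5x+7y).\tag{4}$$

*The factors of $G_2$ have slopes in $(2/5,3/7)$.* The upper bound holds because $G_2$ is saturated in $K^{\oplus5}$ and $\operatorname{Hom}(K,G_2)=0$. So each factor has $x\ge1$.

If the lower bound failed, there would be exactly two factors, with $(x,y)=(1,3)$ and $(1,0)$. By (4), the second would have $n=0$, so $A$ would be a quotient of $G_2$. But $\operatorname{Hom}(G_2,A)^\vee=\operatorname{Ext}^2(A,G_2)$ vanishes, because $\operatorname{Ext}^1(A,G_1)=\operatorname{Ext}^2(A,K)=0$.

*The map $A\otimes L_s\to G_2$ is onto.* Otherwise we obtain $X$ with $(x,y,n)=(7,3,2)$. All its factors have $x,y\ge1$, and hence $n\ge1$. A single factor violates (4), since $120>112$. Two factors would have $n=1$ and $y=1,2$, so (4) would give $x\le3$ and $x\le2$ respectively. These cannot add up to 7. ∎

**Corollary 5.2.** *The map $P\to\widetilde Z(W)$ is an open immersion. Hence $S$ is a connected component of the scheme $Z(W)$.*

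*Proof.* Apply $\operatorname{Hom}(-,\mathcal O_t)$ to the presentation. This identifies $\operatorname{Hom}(\mathcal O_s,\mathcal O_t)$ with the space of maps $B_s\to B_t$ that carry $A_s$ into $A_t$. So $P\to\widetilde Z(W)$ is injective.

Locally $G_1\cong\mathcal O^3\oplus\mathfrak m_s$, so $\operatorname{Hom}(G_1,\mathcal O_s)$ has dimension 5. The presentation identifies this space with the space of maps $\varphi:A_s\to(V^\vee\otimes B_s)/A_s$ such that
$$\sum\omega_{w_i}(\varphi a_i,a)=0\qquad\text{for all }\sum w_i\otimes a_i\in L_s,\ a\in A_s .$$
A tangent vector to $\widetilde Z(W)$ satisfies $\omega_w(\varphi a',a)=-\omega_w(a',\varphi a)$, so it lies in this space. Since $\dim P=5$, the scheme $\widetilde Z(W)$ is smooth of dimension 5 along $P$. Zariski's main theorem finishes the proof. ∎

### 5.3. Connectedness

**Proposition 5.3.** *For a general net $W$, the scheme $Z(W)$ is connected.*

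*Proof.* The singular members of $W$ form a smooth plane sextic $\Gamma$, and each has a one-dimensional kernel.

No subspaces $U_2,U_3\subset V^\vee$ of dimensions 2 and 3 are orthogonal for all of $W$. Indeed, for $\dim U_2\cap U_3=0,1,2$, such pairs depend on $17,15,11$ parameters and impose $18,18,15$ conditions on $W$. So for $U\in\widetilde Z(W)$, the dimension of $U\cap(V^\vee\otimes\ell)$ is never 2 or 3.

Let $\Sigma$ be the projective scheme of pairs $(U,\ell)$, modulo $\mathrm{PGL}_2$, such that $U\in\widetilde Z(W)$ is stable and meets $V^\vee\otimes\ell$ nontrivially. We show that $\Sigma$ is connected.

Take $\ell=\mathbb Ce_1$. The intersection is spanned by a vector $u\otimes e_1$. The second projection $U_4\subset V^\vee$ of $U$ has dimension 4 and is annihilated by $W(u)$. So $u$ spans the kernel of some $w\in\Gamma$. This $w$ is unique because $\Gamma$ contains no line, and $U_4=W(u)^\perp$. We obtain a morphism $\Sigma_{\rm red}\to\Gamma$.

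Given $w$, the subspace $U$ is the graph of a map $\psi:U_4\to V^\vee/\mathbb Cu$. Isotropy means that $w'(\psi a,b)=w'(a,\psi b)$ for all $w'\in W$. The solutions form a vector space $\Lambda_w$ of dimension at least $20-18=2$. It contains the natural map $\psi_0$.

The graph meets $V^\vee\otimes(e_2+\lambda e_1)$ in $\ker(\psi-\lambda\psi_0)$. So it is unstable exactly when $\psi\in\mathbb C\psi_0$. The fibre of $\Sigma$ over $w$ is therefore an image of $\Lambda_w\setminus\mathbb C\psi_0$, which is nonempty and connected. Hence $\Sigma$ is connected.

Finally, the subspaces that meet some $V^\vee\otimes\ell$ form the Chow divisor of $\mathbb P^5\times\mathbb P^1\subset\mathbb P^{11}$. This divisor is ample and invariant, so the complement of the image of $\Sigma$ in $Z(W)$ is affine. Every component of $Z(W)$ is projective of dimension at least $35-30-3=2$. So every component meets the image of $\Sigma$. ∎

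### 5.4. Proof of Theorem D

Pairs consisting of $S$ and a projective frame of $V$ depend on $19+35=54$ parameters. This is the dimension of $\mathrm{Gr}(3,S^2V)$.

By Corollary 5.2, a net $W$ comes from only finitely many such pairs. Indeed, a component of $Z(W)$ determines $S$ and the inclusion $A\subset V^\vee\otimes B$, and hence the frame. So the net of a very general $S$ is general. Proposition 5.3 then gives $S=Z(W)$.

Thus $S\mapsto W$ is a birational map from $\mathcal F_{32}$ to $\mathrm{Gr}(3,S^2V)/\!/\mathrm{PGL}(V)$. Taking the base locus of the net identifies this quotient birationally with $\mathcal F_5$.

The fibres of $\Sigma\to\Gamma$ are unirational and $S$ is not uniruled. So a general point $U$ of $S$ lies outside the Chow divisor. By Kronecker's normal form, $U=\langle a_i\otimes e_2-a_{i+1}\otimes e_1\rangle_{0\le i\le4}$ for some basis $a_0,\dots,a_5$ of $V^\vee$. Isotropy of $U$ says exactly that $W$ consists of Hankel matrices in this basis. So the Grassmannian $\mathrm{Gr}(3,11)$ of Hankel nets dominates the universal surface. ∎

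## 6. Genus 26

We reconstruct the surface from data on a curve, in the spirit of Mukai's treatment of genus 11 [Mu2].

### 6.1. A twisted double plane

Let $d=25$, and let $T$ be the moduli space of stable sheaves on $S$ with vector $(5,3,45)$. These sheaves are locally free, since a strictly larger double dual would violate $\chi\le2$. The space $T$ is a K3 surface of Picard rank one. The twisted universal bundle gives an equivalence $\Psi:D^b(S)\to D^b(T,\alpha)$ [Ca].

Put $G_s=\ker(B^\vee\otimes B_s\to\mathcal O_s)$ and
$$F=\Psi(B^\vee),\qquad Q_s=\Psi(\mathcal O_s),\qquad E_s=\Psi(G_s).$$
By Lemma 4.2 these are twisted bundles of rank five, and there is an exact sequence
$$0\to E_s\to F\otimes B_s\to Q_s\to0.\tag{5}$$
The equivalence gives $H^1(\mathcal End\,F)=0$, $\operatorname{Hom}(F,Q_s)=B_s$ and $\dim\operatorname{Hom}(E_s,Q_s)=5$.

The vectors $(2,-1,13)$, $(0,0,1)$, $(5,-3,45)$ form a basis of the Mukai lattice of $S$. So $[F]$, $[Q_s]-[F]$, $[\mathrm{pt}]$ form a basis of the numerical Grothendieck group of $(T,\alpha)$. In the corresponding coordinates $(a,b,n)$, the rank is $5a$ and
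$$\chi(v,v)=2a^2-2b^2+10an .$$
In particular, every twisted bundle of rank five is stable, and every nonzero map between two of them is injective.

The class $h=c_1(Q_s)-c_1(F)$ is effective, with $h^2=2$. So $|h|$ presents $T$ as a double plane. Let $\iota$ be the covering involution.

**Lemma 6.1.** *For every smooth $C\in|h|$, the bundle $F|_C$ is simple. The restriction map $\operatorname{Hom}_T(E_s,Q_t)\to\operatorname{Hom}_C(E_s|_C,Q_t|_C)$ is bijective.*

*Proof.* It suffices to show that $\operatorname{Ext}^1(F,F(-h))=0$ and $\operatorname{Ext}^1(E_s,Q_t(-h))=0$. The classes involved are
$$F=(1,0,0),\quad F(-h)=(1,-5,5),\quad E_s=(1,-1,0),\quad Q_t(-h)=(1,-4,3).$$
A stable class satisfies $5an\le b^2-a^2+1$.

By Lemma 4.1, the factors of a nonsplit extension of the first kind have $-5a<b\le0$. For them,
$$5a(n+b)\le b(b+5a)+1-a^2 .$$
So $n+b\le0$, with strict inequality if $b<0$. Some factor has $b<0$, yet the sum of $n+b$ over all factors is zero. This is a contradiction.

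For the second kind, the factors have $-4a<b\le-a$, and
$$5a(n+a+b)\le(b+a)(b+4a)+1 .$$
So $n+a+b\le0$, with strict inequality if $b<-a$. This gives the same contradiction. ∎

### 6.2. The hermitian structure

The involution $\iota$ acts by $-1$ on $H^2(\mathcal O_T)$, so $\iota^*\alpha=\alpha^{-1}$. Hence $D=\iota^*(-)^\vee$ is a duality on $\alpha$-twisted bundles, defined up to a line bundle.

The class $(1,b,n)$ of $DF$ satisfies $b^2=5n$, so $5\mid b$. After twisting $D$ by a power of $h$ we have $[DF]=[F]$. Then $DF\cong F$ by stability.

This isomorphism defines an anti-automorphism $\sigma$ of $\mathcal End\,F$ covering $\iota$. Since $F$ is simple and $\operatorname{Pic}T$ is torsion-free, $\sigma^2=1$. We call elements fixed by $\sigma$ *self-adjoint*.

**Lemma 6.2.** *The subbundle $E_s\subset F\otimes B_s$ is isotropic for the tensor product of the pairing on $F$ with the skew form on $B_s$.*

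*Proof.* The stable bundle $DE_s$ has the class of $Q_s$. It cannot be orthogonal to all $Q_t$, because $\Psi$ is an equivalence. So $DE_s\cong Q_{\tau(s)}$ for an injective morphism $\tau:S\to S$. A K3 surface of Picard rank one and degree greater than two has no nontrivial automorphism [Hu, Ch. 15]. Hence $\tau=\mathrm{id}$.

Applying $D$ to (5) gives a surjection $F\otimes B_s^\vee\to Q_s$ whose kernel is the annihilator of $E_s$. This surjection is induced by an isomorphism $B_s^\vee\to\operatorname{Hom}(F,Q_s)=B_s$, which therefore carries the annihilator of $E_s$ to $E_s$. As $s$ varies, these isomorphisms identify $B$ with a twist of $B^\vee$. Since $B$ is simple, they are given by the skew form. ∎

A *hermitian bundle* on a curve $C$ of genus two is a bundle $F$ with a perfect $\iota$-symmetric pairing $F\otimes\iota^*F\to\mathcal O_C$. Here $\iota$ is the hyperelliptic involution.

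For smooth $C\in|h|$, trivialize $\alpha|_C$. The involution $\sigma$ gives an $\iota$-symmetric pairing on $F|_C$ with values in a linearized line bundle $L$. At a Weierstrass point the pairing cannot be skew, because the rank is odd. So $L$ descends to $\mathbb P^1$, and after twisting $F|_C$ we may take $L=\mathcal O_C$. Thus $F|_C$ is a hermitian bundle, defined up to tensoring by $\operatorname{Pic}^0C$.

The pushforward of $\mathcal End\,F|_C$ to $\mathbb P^1$ splits as $\mathfrak h\oplus\mathfrak u$, its self-adjoint and skew-adjoint parts. Each has rank 25. Riemann–Roch gives $\chi(\mathfrak h)+\chi(\mathfrak u)=-25$. The holomorphic Lefschetz formula gives $\chi(\mathfrak h)-\chi(\mathfrak u)=6\cdot5/2=15$. With Lemma 6.1, we obtain
$$h^0(\mathfrak h)=1,\qquad\chi(\mathfrak h(1))=20,\qquad h^0(\mathfrak u)=0,\qquad h^1(\mathfrak u)=20.\tag{6}$$

### 6.3. Reconstruction

**Proposition 6.3.** *The curve $C$ and the hermitian bundle $F|_C$ determine $S$.*

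*Proof.* Let $\mathrm{Quot}$ be the scheme of subsheaves of $F|_C\otimes\mathbb C^2$ of rank 5 and degree $-2$. Let $P\to S$ be the bundle of projective frames of $B$. Sequence (5) defines a map $P\to\mathrm{Quot}$. By Lemma 6.1 this map is injective, and the tangent spaces of $\mathrm{Quot}$ along its image have dimension 5. So it is an open immersion.

Suppose that $S'$ gives the same hermitian bundle, with open subset $P'\subset\mathrm{Quot}$. We will show that $P\cap P'\ne\emptyset$. Then $S\times\mathbb P^3$ and $S'\times\mathbb P^3$ are birational. Taking maximal rationally connected quotients gives $S\cong S'$.

*Step 1.* For $(s,\ell)\in\mathbb P(B)$, let $\psi_1:E_s\to F$ be the projection along $F\otimes\ell$. Let $\psi_2$ be a complementary projection. The map $\psi_1$ is nonzero, since $E_s\not\cong F$. So $\det\psi_1$ defines a curve $C_{s,\ell}\in|h|$. Curves in $|h|$ are smooth away from the ramification curve, so $\psi_1$ has corank at most one there.

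The morphism $\mathbb P(B)\to|h|$ is surjective. To see this, let $\xi$ be half the relative anticanonical class of $\mathbb P(B)$. The hyperplane class pulls back to $5\xi+\lambda H$ for some $\lambda$. Its square is nonzero, because $4\xi^2=c_1(B)^2-4c_2(B)$ has degree $-6$ on $S$.

By Lemma 6.2, the map $\psi_2\circ\operatorname{adj}\psi_1:F\to F(h)$ is self-adjoint.

*Step 2.* Fix $x\in T$ off the ramification curve. Let $\mathfrak H_x\subset\operatorname{End}F_x$ be the space of values at $x$ of self-adjoint maps $F\to F(h)$. Since $H^1(\mathcal End\,F)=0$, this space can be computed on any smooth curve of $|h|$ through $x$. By (6), it has codimension at most 6.

The rank one locus $\Sigma_x\subset\mathbb P(\mathfrak H_x)$ is thus a section of $\mathbb P^4\times\mathbb P^4$ by at most six hyperplanes. So it is connected. Step 1 gives a morphism from a nonempty projective variety,
$$\theta:\{(s,\ell):x\in C_{s,\ell}\}\to\Sigma_x,\qquad(s,\ell)\mapsto[(\psi_2\operatorname{adj}\psi_1)(x)] .$$

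*Step 3: $\theta$ is surjective.* Let $C$ be any smooth curve of $|h|$ through $x$. Let $m\in H^0(h|_C)$ have divisor $x+\iota x$. For a self-adjoint map $\varphi:F|_C\to F(h)|_C$ of rank one at $x$, put
$$E_\varphi=\ker\big((\varphi,-m):F|_C^{\oplus2}\to F(h)|_C\big).$$
The cokernel has length 8, so $E_\varphi\in\mathrm{Quot}$. This point depends algebraically on $\varphi$.

We have $E_\varphi\in P$ exactly when $\varphi=\psi_2\operatorname{adj}\psi_1|_C$ for a frame with $\det\psi_1|_C=m$. Moreover $\varphi(x)$ determines $\varphi$ up to $\mathbb Cm$, and adding a multiple of $m$ only changes $\psi_2$. Therefore
$$E_\varphi\in P\iff[\varphi(x)]\in\theta\{(s,\ell):x\in C_{s,\ell}\ne C\}.\tag{7}$$
The left side is an open condition, and $\varphi\mapsto[\varphi(x)]$ is an open map. So the set on the right is open in $\Sigma_x$. Varying $C$ shows that the image of $\theta$ is open. It is also closed, so it is all of $\Sigma_x$.

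*Step 4.* Return to the given curve $C$, and choose a non-Weierstrass point $x\in C$. By Step 1 for $S'$, there is a point $E_\varphi\in P'$ with $\varphi=\psi_2'\operatorname{adj}\psi_1'|_C$ and $\det\psi_1'|_C=m$. For every constant $\lambda$, the map
$$\varphi-\lambda m=(\psi_2'-\lambda\psi_1')\operatorname{adj}\psi_1'|_C$$
has generic rank at least 4.

By Step 3, $[\varphi(x)]=\theta(s,\ell)$ for some $(s,\ell)$. If $C_{s,\ell}=C$, then some $\varphi-\lambda m$ would have rank at most one along $C$, which is impossible. So $C_{s,\ell}\ne C$, and (7) gives $E_\varphi\in P$. ∎

### 6.4. Proof of Theorem E

Let $\mathcal M$ be the stack of pairs consisting of a genus two curve and a rank five hermitian bundle on it. By (6), at the points constructed above it has finite stabilizers and dimension at most $3+20=23$.

Our data consist of $S$, a curve $C\in|h|$ and a twist in $\operatorname{Pic}^0C$. They depend on $19+2+2=23$ parameters. The map from these data to $\mathcal M$ is generically finite, for three reasons.

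- The surface $S$ is determined, by Proposition 6.3.
- Only countably many $S$ give the same $T$, so $T$ is a general double plane. For such a surface, $|h|\dashrightarrow\mathcal M_2$ is generically finite. Indeed, for a sextic $u^6+v^6+zu^3v^2+O(z^2)$, the differential at the line $z=0$ is injective.
- A twist that preserves $F|_C$ is 5-torsion.

The data therefore dominate an irreducible component $\mathcal M_0$ of $\mathcal M$. Proposition 6.3 gives a dominant rational map $\mathcal M_0\dashrightarrow\mathcal F_{26}$.

It remains to cover $\mathcal M$ by countably many irreducible rational families. Since $\mathbb C$ is uncountable, one of them then dominates $\mathcal M_0$.

Write $C$ as $y^2=f(t)$ with $f$ monic of degree six, and put $C^\circ=C\setminus\{\infty_\pm\}$. By Tsen's theorem, a hermitian bundle of rank at least two on $C^\circ$ has an isotropic line subbundle $M$. Since $C^\circ$ is affine and the pairing is perfect, the hyperbolic plane $M\oplus\iota^*M^\vee$ splits off orthogonally. Doing this twice gives
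$$F|_{C^\circ}\cong M_0\perp(M_1\oplus\iota^*M_1^\vee)\perp(M_2\oplus\iota^*M_2^\vee).$$
The form on $M_0$ is unique up to a constant. By Riemann–Roch, each $M_i$ is represented by an effective divisor of degree at most two on $C^\circ$.

So the restriction to $C^\circ$ is specified by $f$ and at most six points of $C^\circ$. For each number of points, these data form an irreducible rational variety, because the points impose linear conditions on $f$.

To extend the bundle over $C$, one chooses an arbitrary lattice at $\infty_+$. The lattice at $\infty_-$ is then its dual. The lattices at $\infty_+$ form the affine Grassmannian of $\mathrm{GL}_5$, which is a countable union of affine spaces.

This gives the required families. Hence $\mathcal M_0$ and $\mathcal F_{26}$ are unirational, which completes the proofs of Theorems E and A. ∎
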